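\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dens}{\operatorname{dens}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{conjecture}{Conjecture}

\title{Stable Ergodicity for Partially Hyperbolic Diffeomorphisms of Class
$C^r$, $r>2$, with Arbitrary Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the stable ergodicity conjecture of Pugh and Shub in each
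differentiability class $r>2$: an open and dense set of $C^r$ volume preserving
partially hyperbolic diffeomorphisms consists of Kolmogorov automorphisms.
The same holds among partially hyperbolic symplectomorphisms and among
conservative skew products over an Anosov diffeomorphism. The center may have
any dimension, and no bunching, pinching or dynamical coherence is assumed.
\end{abstract}

\section{Introduction}

The argument of Hopf \cite{Hop39}, as completed by Anosov \cite{An67}, deduces
ergodicity from the fact that an invariant set is, up to measure zero, a union
of stable leaves and also a union of unstable leaves. For an Anosov system these
leaves fill all directions. Grayson, Pugh and Shub \cite{GPS94} discovered that
the argument can survive, and be stable under perturbation, when a center
direction is left over. This led to the following conjecture.

\begin{conjecture}[\cite{PS00}]\label{c.main}
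Among the $C^r$ volume preserving partially hyperbolic diffeomorphisms of a
closed connected manifold, $r\ge2$, the ergodic ones contain an open and dense
set.
\end{conjecture}

Pugh and Shub proposed to prove it by showing that accessibility is open and
dense, and that it implies ergodicity. Burns and Wilkinson \cite{BW10} proved
the implication for \emph{center bunched} systems, those for which the
non-conformality of the center is weaker than the hyperbolicity. Bunching is
automatic for a one-dimensional center, and in that case the conjecture was
proved in \cite{RRU08}. In the $C^1$ topology, density of stable accessibility
is due to Dolgopyat and Wilkinson \cite{DW03}, and density of stable ergodicity
to Avila, Crovisier and Wilkinson \cite{ACW21}.

For $r\ge2$ and larger centers, density was obtained for compact group
extensions \cite{BW99}, and then for two-dimensional centers by Horita and
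Sambarino \cite{HS}, Avila and Viana \cite{AV20}, and Leguil and Pi\~neyr\'ua
\cite{LP}. Leguil and Zhang \cite{LZ} treated centers of any dimension under a
strong pinching condition. All these results reach ergodicity through center
bunching and use a center foliation. See \cite{AU26,Co26} for recent work on
stable ergodicity with two-dimensional center.

The starting point of this paper is the work of Horita and Sambarino, whose
main theorem concerns symplectomorphisms and conservative skew products. We
remove its hypotheses on the center, and treat general volume preserving maps as
well. The following is a short form of Theorem~\ref{t.main}.

\begin{maintheorem}\label{t.intro}
Let $2<r\le\infty$. Ergodicity holds on a $C^r$ open and dense subset of
\begin{itemize}
\item the $C^r$ volume preserving partially hyperbolic diffeomorphisms of any
closed connected manifold;
\item the $C^r$ partially hyperbolic symplectomorphisms of any closed connected
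symplectic manifold.
\end{itemize}
\end{maintheorem}

We do not settle the endpoint $r=2$ of Conjecture~\ref{c.main} (see
Remark~\ref{r.two}), nor whether accessibility alone implies ergodicity.

Without bunching, long $su$-paths may distort small sets so much that density
points cannot be carried along them. We use long paths only to carry the
\emph{support} of a measure. Densities are compared by means of short loops with
four legs. At each point and scale there is a convex set $\RR\subset E^c$ on
which these loops act almost as translations; this follows from domination
alone. If the translations span $\RR$, a set saturated by both foliations
satisfies a Harnack inequality: its density at one scale is almost bounded below
by its density at the previous scale. Hence neither the set nor its complement
can have density zero at such a point. The loops do span at Lyapunov regular
points, unless $E^s$ is abnormally regular along an unstable leaf or vice versa,
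and this can be excluded by a $C^r$ small perturbation.

Several ingredients have antecedents. The boxes below are relatives of the
juliennes of \cite{GPS94,PS00,BW10} and of the balls of Nagel, Stein and Wainger
\cite{NSW85}. Measuring non-integrability by the irregularity of $E^s$ along
unstable leaves is the idea of the templates of Tsujii \cite{Ts18} and Tsujii
and Zhang \cite{TZ23}. The exclusion of parameters is in the spirit of
\cite{Ts05,LZ}. Degree arguments for accessibility appear in \cite{DW03}, and
continuity points of Lyapunov exponents are used in \cite{BV05}.

\subsection{Setting}

Let $M$ be a closed connected smooth Riemannian manifold with a smooth
probability volume $m$. A diffeomorphism $f$ is \emph{partially hyperbolic} if
there is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero
bundles and $\la<1$ such that, for a suitable metric and all unit vectors
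$v^*\in E^*_x$,
\[
|Df\,v^s|<\la\min\{1,|Df\,v^c|\},\qquad
\max\{1,|Df\,v^c|\}<\la\,|Df\,v^u| .
\]
The bundles $E^s,E^u$ are tangent to invariant foliations $W^s,W^u$. An
\emph{$su$-path} is a finite concatenation of arcs in their leaves. The
\emph{accessibility class} of $x$ is the set of endpoints of $su$-paths from $x$,
and $f$ is \emph{accessible} if there is only one class. A measurable set is
\emph{bi-essentially saturated} if it agrees, up to null sets, with a union of
stable leaves and with a union of unstable leaves.

Fix $2<r\le\infty$. If $r$ is not an integer, $C^r$ means the little H\"older
class, in which composition and inversion are continuous. We denote by $\EE$ any
one of the following Baire spaces, with the $C^r$ topology:
\begin{itemize}
\item $\EE^r_m$, the partially hyperbolic diffeomorphisms preserving $m$;
\item $\EE^r_\omega$, those preserving a symplectic form $\omega$, where $m$ is
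the Liouville measure;
\item $\EE^r_{sp}$, the partially hyperbolic skew products
$(x,y)\mapsto(Ax,g_x(y))$ of $M_0\times F$ with center tangent to the fibers.
Here $A$ is a fixed $C^r$ volume preserving Anosov diffeomorphism, $\dim F\ge2$,
and each $g_x$ preserves a fixed volume on $F$.
\end{itemize}

\noindent\textbf{Examples.} The space $\EE^r_m$ contains all conservative
perturbations of partially hyperbolic toral automorphisms and of partially
hyperbolic translations on compact homogeneous spaces. It also contains the
perturbations of $A\times g$, as soon as $A$ dominates the conservative map $g$.
Open sets of the latter are not center bunched.

\subsection{Statements of Results}

The first result is a criterion for an individual diffeomorphism. Roughly, a
point is \emph{twisted} if short $su$-loops near it move in every center
direction almost as far as the derivative of $f$ allows. The precise notion is
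Definition~\ref{d.twist}; it depends on an auxiliary integer $N$.

\begin{maintheorem}\label{t.crit}
Let $f\in\EE^r_m$ be accessible. Suppose that, for some $N$, all points of a set
of positive measure are twisted. Then every bi-essentially saturated set has
measure $0$ or $1$. In particular $f$ has the Kolmogorov property, and is mixing
and ergodic.
\end{maintheorem}

The main result says that the criterion applies on an open and dense set.

\begin{maintheorem}\label{t.main}
Let $2<r\le\infty$ and let $\EE$ be $\EE^r_m$, $\EE^r_\omega$ or $\EE^r_{sp}$.
There is an open and dense subset of $\EE$ all of whose elements are accessible
and have the Kolmogorov property. In particular, $C^r$ stable ergodicity is
dense in $\EE$.
\end{maintheorem}

\textbf{Organization of the paper:} Section~\ref{s.basic} describes $su$-paths
at small scales. Section~\ref{s.pert} contains the perturbation argument.
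Theorem~\ref{t.crit} is proved in Section~\ref{s.crit}. In
Section~\ref{s.regular} we show that regular points are twisted, and
Section~\ref{s.main} completes the proof of Theorem~\ref{t.main}.

\section{Basic facts on short $su$-paths}\label{s.basic}

From now on $f$ belongs to a small open set $\UU\subset\EE$. We use the
following standard facts \cite{BP74,HPS77,PSW97,BW10}. They hold uniformly on
$\UU$, for some $\alpha\in(0,1)$ with $2+\alpha\le r$.
\begin{itemize}
\item[(F1)] The bundles $E^s,E^c,E^u$ are $\alpha$-H\"older. They, and the local
leaves of $W^s,W^u$, vary continuously with $f$ in the $C^1$ topology.
\item[(F2)] Local leaves are uniformly $C^{2+\alpha}$, and their $2$-jets are
$\alpha$-H\"older functions of the base point. (The second assertion follows by
interpolation from the first and from H\"older dependence in the $C^0$
topology.)
\item[(F3)] The conditional measures of $m$ on local leaves have positive
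densities. The logarithm of the ratio of the densities at two points of a local
leaf is an $\alpha$-H\"older function of the pair.
\item[(F4)] Every set in the Pinsker algebra of $(f,m)$ is bi-essentially
saturated.
\end{itemize}

Fix an integer $N\ge1$ and put
\[
\nu(x)=\|D_xf^N|_{E^s}\|^{1/N},\qquad \mu(x)=\|(D_xf^N|_{E^u})^{-1}\|^{-1/N}.
\]
Constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on
$\UU$ and $N$. It is important that \emph{the exponents
$\gamma_0,\gamma,\eps$ introduced below do not depend on $N$}.

Fix $x\in M$ and a small scale $\ell>0$. Write $x_j=f^j(x)$, and define
\[
s_0=u_0=\ell,\quad s_{j+1}=\nu(x_j)s_j,\quad u_{j+1}=\mu(x_j)u_j,\quad
d_j=\max\{s_j,u_j\}\qquad(j\in\mathbb Z).
\]
Cutting an orbit into blocks of length $N$ in the $N$ possible ways, we get for
$i\le j$
\begin{equation}\label{e.rates}
\begin{aligned}
\|Df^{j-i}|_{E^s_{x_i}}\|&\le C\frac{s_j}{s_i},&
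\|Df^{i-j}|_{E^c_{x_j}}\|&\le C\la^{j-i}\frac{s_i}{s_j},\\
\|Df^{i-j}|_{E^u_{x_j}}\|&\le C\frac{u_i}{u_j},&
\|Df^{j-i}|_{E^c_{x_i}}\|&\le C\la^{j-i}\frac{u_j}{u_i}.
\end{aligned}
\end{equation}
Let $n_+>0$ be the first $j$ with $u_j\ge1$, and $n_-<0$ the last $j$ with
$s_j\ge1$. We call $[n_-,n_+]$ the \emph{window}. The ratios
$|n_\pm|/\log(1/\ell)$ are bounded above and below independently of $N$. Consider
the Minkowski sum
\[
\RR=\sum_{j=n_-}^{n_+}Df^{-j}\{e\in E^c_{x_j}:|e|\le s_ju_j\}\subset E^c_x .
\]
It is the unit ball of a norm $|\cdot|_\RR$, whose dual norm is
\[
\kappa(\xi)=\sum_{j=n_-}^{n_+}s_ju_j|\xi_j|,\qquad
\xi_j=\xi\circ Df^{-j}|_{E^c_{x_j}} .
\]
We write $O_\RR(\delta)$ for a vector with $\RR$-norm at most $C\delta$. By
\eqref{e.rates}, the $j$-th summand of $\RR$ has radius at most
$C\ell\la^{n_+}$ if $j\ge0$, and $C\ell\la^{|n_-|}$ if $j\le0$. So there is
$\gamma_0\in(0,1)$ with
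\begin{equation}\label{e.size}
\la^{|n_\pm|}\le C\ell^{\gamma_0},\qquad
\{|t|\le\ell^2\}\subset\RR\subset\{|t|\le C\ell^{1+\gamma_0}\}.
\end{equation}
We set once and for all
\[
\gamma=\alpha\gamma_0/2,\qquad \eps=\alpha\gamma/4 .
\]

We identify a neighborhood of $x_j$ with a ball in $T_{x_j}M$ by the exponential
map. In these charts $f$ reads $z\mapsto A_jz+h_j(z)$, where $A_j=D_{x_j}f$, the
$h_j$ are uniformly $C^{2+\alpha}$, and $h_j(0)=0$, $Dh_j(0)=0$. The $j$-th
iterate of a point $z$, or of a tangent vector $v$, is written $z_j$ or $v_j$.
Superscripts $s,c,u$ denote components in the splitting at $x_j$.

\begin{lemma}\label{l.chart}
Let $\eta>0$ be small, depending on $\UU$ and $N$. For
$(b,t,a)\in E^s_{x_{n_-}}\times E^c_x\times E^u_{x_{n_+}}$ with
$|b|,|t|/\ell,|a|<\eta$, there is a unique point $z$ with $|z_j|<C\eta d_j$ on
the window and
\[
z^s_{n_-}=b,\qquad z^c_0=t,\qquad z^u_{n_+}=a .
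\]
Two such points satisfy $|z_j-z'_j|\le Cd_jD(z,z')$ on the window, where
$D(z,z')=|b-b'|+|t-t'|/\ell+|a-a'|$.
\end{lemma}

\begin{proof}
Solve $z_{j+1}=A_jz_j+h_j(z_j)$ by variation of constants: forward from $n_-$
for the $s$-component, backward from $n_+$ for the $u$-component, and outward
from $0$ for the $c$-component. Use the norm $\|z\|=\max|z_j|/d_j$. By
\eqref{e.rates} the terms coming from $(b,t,a)$ have norm at most
$C(|b|+|t|/\ell+|a|)$. On a ball of radius $C\eta$ we have
$|h_i(z_i)-h_i(z_i')|\le C\eta d_i^2\|z-z'\|$. Moreover
\[
\sum_{n_-\le i<j}\frac{s_j}{s_i}d_i^2\le Cd_j,\qquad
\sum_{0\le i<j}\frac{u_j}{u_i}d_i^2\le Cd_j,
\]
and the same holds with time reversed. Hence the equation is a fixed point
problem for a contraction with constant $C\eta$.
\end{proof}

Thus $(b,t,a)$ are $C^1$ coordinates on a neighborhood $\OO$ of $x$. Since
$\sum d_j^\alpha\le C$ over the window and $\nu,\mu$ are H\"older, the bounds
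\eqref{e.rates} hold, within the window, along the orbit of every $z\in\OO$.
For a tangent vector $v$ at $z$, variation of constants gives
\begin{equation}\label{e.duh}
dt(v)=Df^{-k}v_k^c+\sum_{k\le j<0}Df^{-j-1}\big(Dh_j(z_j)v_j\big)^c
\qquad(n_-\le k\le0),
\end{equation}
where the powers of $Df$ are taken along the orbit of $x$. There is a similar
formula for $0\le k\le n_+$, with minus the sum over $0\le j<k$.

The next lemma shows that the slopes of the strong foliations are bounded, and
H\"older, \emph{in the norm of $\RR$}.

\begin{lemma}\label{l.slope}
For $z\in\OO$ and $v\in E^u(z)$,
\[
|v|+|db(v)|\le C\ell\,|da(v)|,\qquad |dt(v)|_\RR\le C|v|/\ell .
\]
Write $dt=U(z)\,da$ on $E^u(z)$. Then
$|U(z)e-U(z')e|_\RR\le CD(z,z')^\alpha|e|$. The symmetric statements hold for
$E^s(z)$, on which we write $dt=S(z)\,db$.
\end{lemma}

\begin{proof}
We have $|v_j|\le Cu_j|da(v)|$ on the window, which gives the first inequality.
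For $j\le0$ we also have $|v_j|\le Cu_j|v|/\ell$ and $\|Dh_j(z_j)\|\le Cs_j$. So
each term of \eqref{e.duh}, with $k=n_-$, lies in $C|v|/\ell$ times the
corresponding summand of $\RR$. This gives the second inequality.

Let $v\in E^u(z)$ and $v'\in E^u(z')$ have the same unit vector $e$ as
$a$-component. Their backward iterates are obtained by two products of linear
maps, whose $i$-th factors differ by $O(|z_i-z_i'|^\alpha)$. All partial products
obey \eqref{e.rates}. Telescoping,
\begin{equation}\label{e.vec}
|v_j-v_j'|\le Cu_j\sum_{i=j}^{n_+}|z_i-z_i'|^\alpha\le Cu_jD(z,z')^\alpha .
\end{equation}
Also $\|Dh_j(z_j)-Dh_j(z_j')\|\le Cs_jD(z,z')$ for $j\le0$. Now subtract the two
formulas \eqref{e.duh}.
\end{proof}

To compare different base points, we define an intrinsic norm. If
$v=v'+v''+v'''\in E^s(z)\oplus E^c(z)\oplus E^u(z)$, put
\[
\|v\|_\ell=|Df^{n_-}v'|+|v''|_\RR+|Df^{n_+}v'''|,
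\]
where the window and $\RR$ are those of the point $z$ at scale $\ell$. Halving
$\ell$ changes the window by boundedly many steps, so
$\|\cdot\|_{\ell/2}\asymp\|\cdot\|_\ell$.

\begin{lemma}\label{l.metric}
If $\eta$ is small enough, the following hold on $\OO$.
\begin{enumerate}
\item The density $\varrho$ of $m$ in the coordinates $(b,t,a)$ satisfies
\[
|\log\varrho(z)-\log\varrho(z')|\le C\big(D(z,z')^\alpha+\ell^{\gamma_0}\big).
\]
\item $\|v\|_\ell\asymp|db(v)|+|dt(v)|_\RR+|da(v)|$, where $\RR$ is the set
attached to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differential of $(b,t/\ell,a)$ at $z$ is the composition of
\[
Df^{n_-}|_{E^s(z)}\oplus\ell^{-1}\mathrm{id}|_{E^c(z)}\oplus Df^{n_+}|_{E^u(z)}
\]
with a block matrix. The diagonal blocks of this matrix are the projections onto
$E^s_{x_{n_-}}$, $E^c_x$, $E^u_{x_{n_+}}$. Its other blocks are
$O(\ell^{\gamma_0})$, by \eqref{e.rates}, \eqref{e.size} and
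Lemma~\ref{l.slope}. The logarithms of the Jacobians of the first map and of the
projections vary by $O(D^\alpha)$. This proves (1).

The weights $s_j,u_j$ of $z$ are comparable with those of $x$, and the windows
differ by a bounded amount. We may therefore use the weights and the window of
$x$ to define the set $\RR(z)$. Take $v=\sum_jDf^{-j}e_j\in\RR(z)$, with
$e_j\in E^c(z_j)$ and $|e_j|\le s_ju_j$. For $0\le i\le j$ we have
\[
\|Dh_i(z_i)\|\,|Df^{i-j}e_j|\le C\eta\,s_iu_i\,\la^{j-i}u_j ,
\]
and the sum of $\la^{j-i}u_j$ over $i\le j\le n_+$ is bounded. Negative times are
symmetric. Applying \eqref{e.duh} to each term of $v$ gives
\[
dt(v)=\sum_jDf^{-j}e_j^c+O_\RR(\eta).
\]
By (F1) it follows that $\frac12\RR\subset dt(\RR(z))\subset2\RR$. Finally,
$db(v)$ and $da(v)$ are $O(\ell^{\gamma_0})$. Together with
Lemma~\ref{l.slope}, this shows that the differential of the coordinates is
block triangular up to $O(\ell^{\gamma_0})$, with bounded entries and uniformly
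invertible diagonal blocks, in the norms of (2).
\end{proof}

Unstable plaques in $\OO$ are graphs over $a$. The \emph{move} $H^u_e$ sends
$(b,t,a)$ to the point of its unstable plaque with last coordinate $a+e$. Its
\emph{model} is
\[
\bar H^u_e(b,t,a)=\Big(b,\ t+\int_0^1U(b,0,a+\sigma e)e\,d\sigma,\ a+e\Big).
\]
The moves $H^s_e$ and their models are defined symmetrically. A \emph{word} $H$
is a composition of $k\le C\ell^{-\eps}$ moves, and $\bar H$ is the composition
of their models. We use words only at points whose model trajectory stays in
$\{|b|,|a|\le\eta/3,\ |t|_\RR\le C\ell^{-\eps}\}$. In this region
$|t|/\ell\le C\ell^{\gamma_0/2}$. Lemma~\ref{l.slope} and induction on $k$ give
\begin{equation}\label{e.word}
H-\bar H=\big(O(k\ell),\ O_\RR(k\ell^\gamma),\ O(k\ell)\big).
\end{equation}
A model word translates $(b,a)$ by a constant. It translates $t$ by a vector
which does not depend on $t$, and which is an $\alpha$-H\"older function of
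$(b,a)$ with constant $Ck$ in the norm of $\RR$.

For $|a|,|b|\le\eta/4$, consider the \emph{loop}
$H^s_{-b}H^u_{-a}H^s_bH^u_a$. Its model acts on $\{(0,t,0)\}$ as the translation
by a vector $\Delta(a,b)=O_\RR(1)$. This vector depends continuously on $(a,b)$,
and $\Delta(0,b)=0$.

\begin{definition}\label{d.twist}
The point $x$ is \emph{twisted at scale $\ell$} if
\[
\max_{|a|,|b|\le\eta/4}|\xi(\Delta(a,b))|\ge\ell^{\eps}\kappa(\xi)
\qquad\text{for all }\xi\in(E^c_x)^* .
\]
It is \emph{twisted} if this holds for all sufficiently small $\ell$.
\end{definition}

\begin{lemma}\label{l.steer}
Let $x$ be twisted at a small scale $\ell$, and let
$Q=\{|b|,|a|\le\eta/4,\ |t|_\RR\le1\}$.
\begin{enumerate}
\item For all $z,z'\in Q$ there is a word with $\bar H(z)=z'$.
\item There is a neighborhood of $x$ which lies in the accessibility class of
$x$ for every $g$ sufficiently $C^1$ close to $f$.
\end{enumerate}
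\end{lemma}

\begin{proof}
Let $c=\dim E^c$. The convex hull of the vectors $\pm\Delta(a,b)$ contains
$\ell^\eps\RR$. Choose $\Delta_i=\Delta(a_i,b_i)$, $1\le i\le c$, spanning a
parallelepiped of maximal volume. By Cramer's rule each $\Delta(a,b)$ lies in
$\sum_i[-1,1]\Delta_i$. So the linear map $\Gamma(y)=\sum y_i\Delta_i$ satisfies
$|y|_\infty\le\ell^{-\eps}|\Gamma(y)|_\RR$.

For $y_i=k+\sigma$, with $k\in\mathbb Z$ and $\sigma\in[0,1]$, take the $k$-th
power of the loop $(a_i,b_i)$ followed by the loop $(\sigma a_i,b_i)$. Do this
for $i=1,\dots,c$ in turn, and call the result $H_y$. Both $H_y$ and $\bar H_y$
depend continuously on $y$, since the loop $(0,b_i)$ is the identity. The model
$\bar H_y$ translates $\{(0,t,0)\}$ by $\Gamma(y)+O_\RR(1)$. By Brouwer's
theorem, any given vector $O_\RR(1)$ is attained by some $y$ with
$|\Gamma(y)|_\RR\le C$, hence with $O(\ell^{-\eps})$ moves. Two more moves at
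each end give (1).

For (2), consider $(b,y,a)\mapsto H^u_aH^s_bH_y(x)$ on the set where
$|b|,|a|\le\eta/4$ and $|\Gamma(y)|_\RR\le C'$. By \eqref{e.word} it differs
from $(b,\Gamma(y),a)$ by $o(1)$ in the outer coordinates and by $O_\RR(1)$ in
the middle one. If $C'$ is large, Brouwer's theorem shows that its image contains
$\frac12Q$, and so does the image of any uniformly close continuous map. Keeping
the coordinates fixed and using the plaques of $g$ in the moves yields such a
map, by (F1).
\end{proof}

We end with a formula for $\Delta$. In the chart at $x$, write $E^s(z)$ and
$E^u(z)$ as graphs over $E^s_x$ and $E^u_x$. Let $G^s(z)$ and $G^u(z)$ be the
$E^c_x$-components of the graphing maps. By Lemma~\ref{l.slope},
\begin{equation}\label{e.G}
|G^*(z)e|_\RR\le C|e|/\ell\qquad(*=s,u).
\end{equation}

\begin{lemma}\label{l.loop}
Let $p=H^u_a(x)$ and $q=H^s_b(x)$. Then
\[
\Delta(a,b)=G^s(p)q_0^s-G^u(q)p_0^u+O_\RR(\ell^\gamma).
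\]
\end{lemma}

\begin{proof}
Put $y=H^s_b(p)$ and $y'=H^u_a(q)$. By \eqref{e.word},
$\Delta(a,b)=t(y)-t(y')+O_\RR(\ell^\gamma)$.

We first compare $p_0^u$ with $\delta=(y'_0-q_0)^u$. For $\sigma\in[0,1]$ let
$z=H^u_{\sigma a}(x)$ and $z'=H^u_{\sigma a}(q)$. The orbit of $H^s_b(z)$ stays
within $C\ell$ of that of $z$ for $j\ge0$, and
$D(H^s_b(z),z')\le C\ell^{\gamma_0}$. Hence $|z_j-z'_j|\le C\ell^{\gamma_0}$ for
$0\le j\le n_+$. Integrating the first inequality of \eqref{e.vec}, with $j=0$,
over $\sigma$ gives $|\delta-p_0^u|\le C\ell^{1+\gamma}$.

Now expand the unstable leaves of $q$ and $x$ to second order in the chart at
$x$. By (F2) there are quadratic maps $\mathrm{II}_q,\mathrm{II}_x$, which differ
by $O(\ell^\alpha)$, such that
\[
t(y')-t(q)=G^u(q)\delta+\mathrm{II}_q(\delta)+O(\ell^{2+\alpha}),\qquad
t(p)=\mathrm{II}_x(p_0^u)+O(\ell^{2+\alpha}).
\]
Using \eqref{e.G} and the first inclusion in \eqref{e.size}, we get
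\[
t(y')=t(p)+t(q)+G^u(q)p_0^u+O_\RR(\ell^\gamma).
\]
Subtract this from the symmetric formula for $t(y)$.
\end{proof}

\section{Perturbation Lemmas}\label{s.pert}

By Lemma~\ref{l.loop}, a point can fail to be twisted only if some component of
the slope of $E^s$ is very close to a linear function along an unstable plaque.
In this section we exclude that behavior at one fixed scale.

A \emph{datum} at $x$ is a triple
$(\xi,v,L)\in(E^c_x)^*\times E^s_x\times(E^u_x)^*$. We extend $\xi$ by zero on
$E^s_x\oplus E^u_x$, and transport the datum along the whole orbit by
\[
\xi_{j+1}=\xi_jA_j^{-1},\qquad v_{j+1}=A_jv_j,\qquad
L_{j+1}=\big(L_j+\xi_{j+1}D^2h_j(0)(\cdot,v_j)\big)A_j^{-1}.
\]
Its \emph{size} is $Y_j=|\xi_j||v_j|+|L_j|$. Let $p$ be a point with $p_j$ in the
local unstable leaf of $x_j$. Write $E^s(p_j)$ as the graph of
$G_j\colon E^s_{x_j}\to E^c_{x_j}\oplus E^u_{x_j}$, and put
\[
\Phi_j(p)=\xi_j(G_jv_j)-L_j(p_j^u).
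\]
We also use this notation when $E^s(p_j)$ is replaced by the iterates of a nearby
subspace $E(\sigma)\subset T_pM$ depending on a parameter $\sigma$.

\begin{lemma}\label{l.step}
For $E^s$ we have $|\Phi_{j+1}(p)-\Phi_j(p)|\le CY_j|p_j|^{1+\alpha}$. For a
family $E(\sigma)$,
\[
|\partial_\sigma(\Phi_{j+1}-\Phi_j)|\le
CY_j|p_j|\big(\|\partial_\sigma G_j\|+\|\partial_\sigma G_{j+1}\|\big).
\]
\end{lemma}

\begin{proof}
Let $V=Dh_j(p_j)(v_j+G_jv_j)$. The vector $A_j(v_j+G_jv_j)+V$ lies in the graph
of $G_{j+1}$. Applying $\xi_{j+1}$,
\[
\xi_{j+1}(G_{j+1}v_{j+1})-\xi_j(G_jv_j)=\xi_{j+1}(V-G_{j+1}V^s).
\]
Differentiation gives the second inequality. For $E^s$ we have
$\|G_j\|,\|G_{j+1}\|\le C|p_j|^\alpha$ and $p_j=p_j^u+O(|p_j|^2)$. So the right
side equals $\xi_{j+1}D^2h_j(0)(p_j^u,v_j)+O(Y_j|p_j|^{1+\alpha})$. By the
definition of $L_{j+1}$, the same is true of
$L_{j+1}(p_{j+1}^u)-L_j(p_j^u)$.
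\end{proof}

Put $\tau=\la^{\alpha/3}$. A datum with $Y_0>0$ is \emph{$n$-tempered} if
\[
Y_{-k}u_{-k}\le\tau^{-k}Y_0u_0\qquad\text{for }0\le k\le n .
\]
This does not depend on $\ell$. Let $W^u_\rho(x)$ be the closed ball of radius
$\rho$ in the unstable leaf. If $p\in W^u_\rho(x)$, then
$|p_{-k}|\le C\rho\,u_{-k}/u_0$. So Lemma~\ref{l.step} gives, for an $n$-tempered
datum,
\begin{equation}\label{e.tail}
|\Phi_{-k}(p)-\Phi_{-n}(p)|\le C\rho^{1+\alpha}\tau^{2k}Y_0\qquad(0\le k\le n).
\end{equation}
We say that $f$ has \emph{Property $(P_n)$ at $x$} if every $n$-tempered datum at
$x$ satisfies
\[
\max_{p\in W^u_\rho(x)}|\Phi_{-n}(p)|>\tau^nY_0 .
\]
We choose $\rho$ small and then $n_0$ large, both depending only on $\UU$ and
$N$, so that the finitely many requirements below and in
Section~\ref{s.regular} are met.

\begin{lemma}\label{l.sens}
Suppose that $n\ge n_0$ and that an $n$-tempered datum with $|v|=Y_0=1$ violates
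$(P_n)$. Let $J$ be a linear map of bounded norm such that $Jv\in E^c_x$ and
$\xi(Jv)=|\xi|$. Let $p\in W^u_\rho(x)$, and let $E(\sigma)$ be a smooth family
with $E(0)=E^s(p)$ which moves with infinitesimal generator $-J+O(\rho)$. Then
$|\partial_\sigma\Phi_{-n}(p)|\ge\rho$ for $|\sigma|\le\rho$.
\end{lemma}

\begin{proof}
By \eqref{e.tail}, $|\Phi_0|\le\tau^n+C\rho^{1+\alpha}$ on $W^u_\rho(x)$. On the
other hand,
\[
\max|\Phi_0|\ge C^{-1}\rho|L|-C\rho^\alpha|\xi|,\qquad |L|=1-|\xi| .
\]
For $\rho$ small and $n_0$ large, this forces
$|\xi|\ge C^{-1}\rho^{1-\alpha}$.

Since $\|G_0\|\le C\rho^\alpha$, we have
$\partial_\sigma\Phi_0=-|\xi|(1+O(\rho^\alpha))$. Backward iteration contracts
the stable cone, so $\|\partial_\sigma G_{-k}\|\le C\la^k$. By
Lemma~\ref{l.step} and temperedness,
\[
|\partial_\sigma(\Phi_0-\Phi_{-n})|\le C\rho\sum_k\tau^{-k}\la^k\le C\rho .
\]
Hence $|\partial_\sigma\Phi_{-n}|\ge C^{-1}\rho^{1-\alpha}-C\rho\ge\rho$.
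\end{proof}

Let $\TT_N$ be the set of $g\in\UU$ for which there is $n_1$ with the following
property: at every point, each of $g$ and $g^{-1}$ has $(P_n)$ for some
$n\in[n_0,n_1]$.

\begin{proposition}\label{p.dense}
The set $\TT_N$ is open and dense in $\UU$.
\end{proposition}

\begin{proof}
We may normalize data by $|v|=Y_0=1$. They then form a compact set, temperedness
is a closed condition, and everything depends continuously on $(x,g)$ in the
$C^2$ topology. So $(P_n)$ is open in $(x,g)$, and $\TT_N$ is open.

For density, by openness and time reversal it suffices to do the following.
Given $f\in\UU$ and a small compact set $X\subset M$, find $g$ close to $f$ and
$n\ge n_0$ such that $(P_n)$ holds on $X$. Constants in this proof may depend on
$f$ and $X$.

\smallskip\noindent\emph{Step 1: the family.}
Take a chart around $X$, from a fixed finite atlas, in which $m$, $\omega$, or
the fibration with its fiber volume is standard. Let $\mathfrak a$ be the Lie
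algebra of affine vector fields which are, respectively, divergence free,
Hamiltonian, or vertical and constant on each fiber. In each case, for unit
vectors $v\in E^s_x$ and $w\in E^c_x$, some element of $\mathfrak a$ has a linear
part $J$ of bounded norm with $Jv=w$.

Fix a tiling of Euclidean space by translates of a parallelepiped, none of whose
faces contains $E^u_f$ near $X$. Scale it by a small factor $\zeta$, and call the
tiles inside the chart \emph{cubes}. Each cube $Z$ has a concentric \emph{core},
of fixed ratio close to $1$. By transversality, the ratio can be chosen so that
the cores cover at least half of any disk of a fixed small radius near $X$ that
is tangent to a narrow unstable cone.

Rescale each cube to unit size. Cut off each field of $\mathfrak a$, linearly in
the field, so that it is supported in $Z$ and unchanged near the core. This can
be done within the class, by cutting off a primitive, a Hamiltonian, or a
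fiberwise primitive. For each cube choose an independent parameter, uniformly in
the ball of radius $\delta=\zeta^{r'+1}$ in $\mathfrak a$. Here $r'\ge r$ is an
integer, and is as large as we wish if $r=\infty$. Let $h$ be, on each cube, the
time-one map of the cut off field, and put $g=f\circ h$. Then $g\in\EE$, and
$g\to f$ in $C^{r'}$ when $f$ is that smooth, and in any case in
$C^{\min\{r,r'\}}$, as $\zeta\to0$. On each core $h$ is affine.

\smallskip\noindent\emph{Step 2: tests.}
Let $n=\lfloor(\log\zeta)^2\rfloor$ and $n'=C_1n$, with $C_1$ a large integer.
Take $\hat x\in X$, and $e$ in a small fixed ball $\mathbb B$ of
$E^u_f(\hat x)$. Let $p$ be the unique point such that
\begin{itemize}
\item its $E^u_f(\hat x)$-coordinate is $e$;
\item $g^{-i}p$ is close to $g^{-i}\hat x$ for $0\le i\le n'$;
\item $g^{-n'}p$ lies on the local disk $\exp E^u_f(g^{-n'}\hat x)$.
\end{itemize}
Put $E=Dg^{-n'}E^s_f(g^{n'}p)$. By the graph transform, $p$ is exponentially
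close in $n'$ to the unstable plaque of $\hat x$ for $g$, and $E$ is
exponentially close to $E^s_g(p)$. Both are determined by finite orbit segments.

A \emph{label} is a triple $(\hat x,\phi,J)$. Here $J$ is the linear part of an
element of $\mathfrak a$, with $\|J\|\asymp1$. The function $\phi$ of a point $z$
and a subspace has the form $\xi(Gv)-L(z^u)$. It is built, like $\Phi_j$, from a
point of $M$, a splitting at that point with angles bounded below, and a triple
$(\xi,v,L)$ of norm at most $e^{Cn}$. Labels depend on finitely many real
parameters. So for any $C_2$ there is an $e^{-C_2n}$-dense set $\mathcal L$ of at
most $e^{C_3n}$ labels. Given a label and $e\in\mathbb B$, put
\[
T(\sigma)=\phi\big(g^{-n}p,\ Dg^{-n}\exp(-\sigma J)E\big).
\]
We say that $e$ \emph{passes} if $T$ is defined on $[-\zeta,\zeta]$ and
\[
|T(0)|\le2\tau^n,\qquad |T'(\sigma)|\ge\rho/2\quad\text{for }|\sigma|\le\zeta .
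\]

Suppose that $(P_n)$ fails for $g$ at $x\in X$. Take a normalized violating
datum and $J$ as in Lemma~\ref{l.sens}, and approximate $(x,\Phi_{-n},J)$ by a
label of $\mathcal L$. Errors are amplified by at most $e^{Cn}$ in $n$ steps. So,
if $C_1$ and $C_2$ are large, Lemma~\ref{l.sens} shows that \emph{every
$e\in\mathbb B$ passes}. Fix such $C_1,C_2$, and then an integer $K$ with
$e^{C_3}\tau^K<1$.

\smallskip\noindent\emph{Step 3: separated tests.}
Say that $(e_1,\dots,e_K)\in\mathbb B^K$ is \emph{separated} if the corresponding
points $p^1,\dots,p^K$ lie in the cores of distinct cubes $Z_1,\dots,Z_K$, and
none of the points
\[
g^ip^k\quad(0<|i|\le n'),\qquad g^{-i}\hat x\quad(0<i\le n')
\]
lies in these cubes. We claim that, for every $g$ and small $\zeta$, a uniformly
chosen tuple is separated with probability at least $2^{-K-1}$.

The point $p$ is distributed, with bounded density, on a disk tangent to the
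unstable cone. It lies within $C\zeta$ of a prescribed point with probability
$O(\zeta)$. The same bound holds for the event $\dist(g^ip,p)\le C\zeta$, for
$0<|i|\le n'$. Indeed, let $i>0$, and let $w,w'$ belong to a ball of small fixed
radius in the $i$-th image of the disk. If both are within $C\zeta$ of their
$i$-th preimages, then
\[
\dist(w,w')\le\la'\dist(w,w')+2C\zeta
\]
for a fixed $\la'<1$. So such points fill a proportion $O(\zeta)$ of each ball,
and bounded distortion gives the estimate. For $i<0$ the same argument applies on
the disk itself. The unwanted coincidences thus have total probability
$O(K^2n'\zeta)$, which tends to $0$. All $K$ points lie in cores with probability
at least $2^{-K}$, and the claim follows.

\smallskip\noindent\emph{Step 4: exclusion of parameters.}
Fix a label and a tuple. We bound the probability, over the parameters, that the
tuple is separated and all its entries pass. Fix the cubes $Z_1,\dots,Z_K$, for
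which there are at most $\zeta^{-CK}$ choices. Fix also the parameters of all
other cubes, and let $g_0$ be the map obtained by setting the $K$ remaining
parameters to zero.

On our event, the points $p^k$ and their $n'$ preimages are those defined by
$g_0$, by the uniqueness in Step 2. If $h_k$ is the affine map $h$ on the core of
$Z_k$, the forward orbit of $p^k$ follows the $g_0$-orbit of $f(h_kp^k)$ up to
time $n'$. Hence the $k$-th test agrees on the event with a test that depends on
$h_k$ alone.

Let $J_k\in\mathfrak a$ have linear part $J$ and vanish at $p^k$. Replacing $h_k$
by $h_k\circ\exp(\sigma J_k)$ moves no point of this orbit. It replaces $E$ by
$\exp(-\sigma J)E$, and so translates the argument of $T$. On each such curve of
parameters, those which pass have measure at most $8\tau^n/\rho$. By Fubini's
theorem in the affine group, the $k$-th test passes with probability at most
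$C\tau^n\delta^{-\dim\mathfrak a}$.

The $h_k$ are independent, so the event has probability at most
$\zeta^{-C}\tau^{nK}$, where $C$ now depends on $K$ and $r'$. Average over tuples
and sum over labels. By Steps 2 and 3, the probability that $(P_n)$ fails
somewhere on $X$ is at most
\[
2^{K+1}\zeta^{-C}(e^{C_3}\tau^K)^n .
\]
This tends to $0$ with $\zeta$, because $n=\lfloor(\log\zeta)^2\rfloor$.
\end{proof}

\section{Proof of Theorem \ref{t.crit}}\label{s.crit}

Let $\dist_\ell$ be the length distance of the norm $\|\cdot\|_\ell$. For a small
constant $\eta'$ and a measurable set $B$, put
\[
\chi_\ell(x,z)=\max\{0,1-\dist_\ell(x,z)/\eta'\},\qquad
\Theta_\ell(B,x)=\frac{\int_B\chi_\ell(x,z)\,dm(z)}{\int_M\chi_\ell(x,z)\,dm(z)} .
\]
By Lemma~\ref{l.metric} we can choose $\eta'$ so that the functions
$\chi_\ell(x,\cdot)$ and $\chi_{\ell/2}(x,\cdot)$ have the following properties
in the coordinates at $x$ of scale $\ell$. They are supported in $\frac12Q$, are
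uniformly Lipschitz for the norm $|b|+|t|_\RR+|a|$, and have integral
$\asymp m(Q)$.

\begin{lemma}\label{l.diff}
$\Theta_\ell(B,\cdot)\to1_B$ in $L^1(m)$ as $\ell\to0$.
\end{lemma}

\begin{proof}
The kernel $\chi_\ell$ is symmetric. If $\chi_\ell(x,z)>0$, the integrals of
$\chi_\ell(x,\cdot)$ and $\chi_\ell(z,\cdot)$ are comparable, by
Lemma~\ref{l.metric}. So the normalized averaging operators are uniformly bounded
on $L^1$. They converge to the identity on continuous functions, since the
supports have diameter $O(\ell)$.
\end{proof}

The next inequality is the heart of the proof. Its error is multiplicative, so it
keeps its force however small the density is.

\begin{proposition}\label{p.harnack}
If $B$ is bi-essentially saturated and $x$ is twisted at a small scale $\ell$,
then
\[
\Theta_{\ell/2}(B,x)\ge(1-C\ell^\eps)\,\Theta_\ell(B,x).
\]
\end{proposition}

\begin{proof}
For $z=(b,t,a)\in Q$, consider the cell
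\[
\Pi(z)=\{|b'-b|\le\ell^\gamma,\ |t'-t|_\RR\le\ell^{2\eps},\
|a'-a|\le\ell^\gamma\}.
\]
Let $\Pi^\pm(z)$ be its dilations about $z$ by $1\pm C\ell^\eps$. Write
$\dens(\Pi)=m(B\cap\Pi)/m(\Pi)$.

Given $z,z'\in Q$, Lemma~\ref{l.steer} gives a word with $\bar H(z)=z'$. On
$\Pi^+(z)$, the map $H$ differs from the translation by $z'-z$ by
$O(\ell^{1-\eps})$ in the coordinates $b,a$. In the coordinate $t$ the difference
has $\RR$-norm at most
\[
C\ell^{-\eps}(\ell^\gamma+\ell^{\alpha\gamma})\le C\ell^{3\eps}.
\]
Both bounds come from \eqref{e.word} and the description of model words. The
inverse word satisfies the same bounds, so
\begin{equation}\label{e.cells}
\Pi^-(z')\subset H(\Pi(z))\subset\Pi^+(z').
\end{equation}

An unstable move preserves each unstable plaque and is a translation in its
coordinate $a$. Since $f^{n_+}$ preserves $m$, (F3) shows that the move is
absolutely continuous, and that the logarithm of its Jacobian is
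$\alpha$-H\"older for $D$. It also preserves $B$ up to null sets. The same holds
for stable moves. The successive images of $\Pi(z)$ have $D$-diameter
$O(\ell^\gamma)$. So the Jacobian of $H$ is constant on $\Pi(z)$ up to a factor
$1+O(\ell^{\alpha\gamma-\eps})$. By Lemma~\ref{l.metric},
$m(\Pi^-(z'))\ge(1-C\ell^\eps)m(\Pi^+(z'))$. With \eqref{e.cells} we obtain
\begin{equation}\label{e.harn}
\dens(\Pi^+(z'))\ge(1-C\ell^\eps)\,\vartheta\quad\text{for all }z'\in Q,
\qquad\text{where }\vartheta=\sup_{z\in Q}\dens(\Pi(z)).
\end{equation}

Let $\chi$ be either of the two test functions. It varies by $O(\ell^{2\eps})$ on
each cell, and the density $\varrho$ is constant on each cell up to a factor
$1+O(\ell^\eps)$. By Fubini's theorem,
\[
\int_B\chi\,dm=\int_Q\big(\chi(z)+O(\ell^\eps)\big)\dens(\Pi(z))\,dm(z),
\]
and the same formula holds with $\Pi^+$. Recall that
$\int\chi\,dm\asymp m(Q)$, and that all the densities on the right are at most
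$\vartheta$ in the first formula. This gives
$\Theta_\ell(B,x)\le(1+C\ell^\eps)\vartheta$. In the second formula the factor in
parentheses is nonnegative, being an average of $\chi$ times a positive number.
So \eqref{e.harn} gives $\Theta_{\ell/2}(B,x)\ge(1-C\ell^\eps)\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.crit}]
Let $B$ be bi-essentially saturated with $m(B)>0$. Moves are open maps which
preserve $B$ up to null sets and are absolutely continuous, as are their
inverses. So the support of $m|_B$ is a union of stable leaves and of unstable
leaves. By accessibility it is all of $M$. Hence $\Theta_\ell(B,x)>0$ for all $x$
and $\ell$.

If $x$ is twisted, Proposition~\ref{p.harnack} applies at all small scales
$\ell=2^{-k}$. Since $\sum_k2^{-k\eps}<\infty$,
\[
\liminf_{k\to\infty}\Theta_{2^{-k}}(B,x)>0 .
\]
By Lemma~\ref{l.diff}, $\Theta_{2^{-k}}(B,\cdot)\to1_B$ almost everywhere along a
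subsequence. Therefore $B$ contains almost every point of the given set of
twisted points. This cannot be true of both $B$ and $M\setminus B$, so $m(B)=1$.
By (F4) the Pinsker algebra is trivial.
\end{proof}

\section{The loops at regular points}\label{s.regular}

Call $x$ \emph{regular} if it is regular in the two-sided Oseledets theorem, and
the forward and backward Birkhoff averages of $\log\nu$ and $\log\mu$ exist and
agree. Denote these averages by $\bar\nu$ and $\bar\mu$. Let $\chi^s$ be the
largest Lyapunov exponent of $x$ on $E^s$, and $\chi^u$ the smallest on $E^u$.
The \emph{defect} of $x$ is
\[
\operatorname{def}_N(x)=(\bar\nu-\chi^s)+(\chi^u-\bar\mu).
\]
Both terms are nonnegative, by \eqref{e.rates}. The defect measures how far the
scalar bounds $s_j,u_j$ are from being sharp.

\begin{proposition}\label{p.regular}
There is $\eps_0>0$, depending on $\UU$ but not on $N$, such that if
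$f\in\TT_N$, then every regular point with $\operatorname{def}_N(x)<\eps_0$ is
twisted.
\end{proposition}

\begin{proof}
In this proof $\Lambda$ denotes constants depending only on $\UU$. We will
choose a small $\theta>0$, and then $\eps_0$ much smaller than $\theta$. Let
$\ell$ be small, let $\xi\in(E^c_x)^*$ be nonzero, and write
$\kappa=\kappa(\xi)$ and $w_j=s_ju_j|\xi_j|$.

\smallskip\noindent\emph{One end of the window dominates.}
Decompose $\xi$ along the Oseledets splitting. This shows that $\log w_j$ is the
sum of a convex function of $j$, namely a maximum of affine functions, and an
error $o(|j|)+O(1)$ which is uniform in $\xi$ and $\ell$. Hence, for
$j_\pm=\lfloor(1+\theta)n_\pm\rfloor$ and small $\ell$,
\[
\max\{w_{j_-},w_{j_+}\}\ge\ell^{\eps_0}\kappa .
\]
Assume that $w_{j_+}\ge\ell^{\eps_0}\kappa$. The other case follows on replacing
$f$ by $f^{-1}$, which exchanges the two terms in Lemma~\ref{l.loop} and changes
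the weights by bounded factors.

\smallskip\noindent\emph{Choice of the stable leg.}
By the bound on the defect,
\[
\|Df^{j_+-n_-}|_{E^s_{x_{n_-}}}\|\ge\ell^{\Lambda\eps_0}s_{j_+}.
\]
Take $b$ in a direction which realizes this norm, with
$|b|=\ell^{2\Lambda\eps_0}$. Put $q=H^s_b(x)$ and $v=q_0^s$. Since
$|q_j|\le Cs_j|b|$, variation of constants gives
$v=Df^{-n_-}b+O(\ell|b|^2)$. Therefore
\[
|v|\le C\ell,\qquad |Df^{j_+}v|\ge\tfrac12\ell^{3\Lambda\eps_0}s_{j_+}.
\]
Consider the datum $(\xi,v,L)$ with $L=\xi\circ G^u(q)$. By \eqref{e.G},
$|L|\le C\kappa/\ell$. Lemma~\ref{l.loop} says that
\begin{equation}\label{e.phi}
\xi(\Delta(a,b))=\Phi_0(H^u_a(x))+O(\ell^\gamma\kappa).
\end{equation}

\smallskip\noindent\emph{Choice of a tempered time.}
Put $y_j=Y_ju_j$. The recursion for $L_j$ and \eqref{e.rates} give, for
$0\le j\le n_+$,
\[
y_j\le C\Big(|L|\ell+\sum_{i=0}^jw_i\Big)\le C\kappa .
\]
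On the other hand, $y_{j_+}\ge\ell^{\Lambda\eps_0}\kappa$ for a new $\Lambda$.
Let $j$ maximize $y_j\tau^{-j}$ over $0\le j\le j_+$. If $\eps_0$ is small
compared with $\theta$, then $\ell^{\Lambda\eps_0}\tau^{-\theta n_+}\to\infty$ as
$\ell\to0$, and so $j>n_+$. By maximality, the datum $(\xi_j,v_j,L_j)$ at $x_j$
is $j$-tempered, and $y_j\ge y_{j_+}$. Since $u_j\le C\ell^{-\Lambda\theta}$,
\[
Y_j\ge C^{-1}\ell^{\Lambda(\theta+\eps_0)}\kappa .
\]

\smallskip\noindent\emph{Conclusion.}
Property $(P_n)$ holds at $x_j$ for some $n\in[n_0,n_1]$, and $n\le j$ if $\ell$
is small. So there is $p$ with $p_j\in W^u_\rho(x_j)$ and
$|\Phi_{j-n}(p)|>\tau^nY_j$. By \eqref{e.tail}, applied at $x_j$,
\[
|\Phi_{j-n}(p)-\Phi_0(p)|\le C\tau^{2n}Y_j\le\tfrac12\tau^nY_j ,
\]
provided $n_0$ is large. As $j>n_+$ and $\rho$ is small, $p=H^u_a(x)$ for some
$|a|\le\eta/4$. Now \eqref{e.phi} gives
\[
|\xi(\Delta(a,b))|\ge
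\big(C^{-1}\tau^{n_1}\ell^{\Lambda(\theta+\eps_0)}-C\ell^\gamma\big)\kappa .
\]
Choose $\theta$ and $\eps_0$ with $\Lambda(\theta+\eps_0)<\eps$. Since
$\eps<\gamma$, the right side is at least $\ell^\eps\kappa$ for all small $\ell$,
uniformly in $\xi$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

It suffices to find a nonempty open subset of each small open set
$\UU\subset\EE$ on which the conclusion holds. For $g\in\UU$, let
\[
I_N(g)=\int(\log\nu-\log\mu)\,dm,\qquad I(g)=\int(\chi^s-\chi^u)\,dm,
\]
where $\nu,\mu$ are those of $g$ and $N$. Each $I_N$ is continuous. By the
subadditive ergodic theorem, $I=\lim I_N=\inf I_N$. Thus $I$ is upper
semicontinuous, and its continuity points form a residual set. By
Proposition~\ref{p.dense} and Baire's theorem, we may choose
\[
f\in\bigcap_{N\ge1}\TT_N\qquad\text{which is a continuity point of }I .
\]

\begin{lemma}\label{l.acc}
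Every diffeomorphism $C^1$ close to $f$ is accessible.
\end{lemma}

\begin{proof}
Take any ergodic invariant measure of $f$. By the subadditive ergodic theorem,
its typical points have defect less than $\eps_0$ when $N$ is large. They are
therefore twisted, by Proposition~\ref{p.regular}. By Lemma~\ref{l.steer} their
accessibility classes have nonempty interior. Such classes are open, since moves
are open maps.

The union of the classes which are not open is compact and invariant. We have
just seen that it carries no ergodic measure, so it is empty. Since $M$ is
connected, $f$ is accessible.

Let $x$ be a twisted point, and let $V$ be the neighborhood given by
Lemma~\ref{l.steer}. Every $z\in M$ is joined to $x$ by an $su$-path of $f$. By
(F1), every point near $z$ is joined to $V$ by an $su$-path of every $g$ near
$f$. Compactness of $M$ finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t.main}]
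Choose $N$ with $I_N(f)-I(f)<\eps_0$. This is possible because $\eps_0$ does not
depend on $N$. For every $g\in\EE$ close enough to $f$:
\begin{itemize}
\item $g$ is accessible, by Lemma~\ref{l.acc};
\item $g\in\TT_N$, by Proposition~\ref{p.dense};
\item $\int\operatorname{def}_N\,dm=I_N(g)-I(g)<\eps_0$, by continuity at $f$.
\end{itemize}
The regular points of $g$ with defect less than $\eps_0$ therefore have positive
measure. They are twisted by Proposition~\ref{p.regular}. By
Theorem~\ref{t.crit}, $g$ has the Kolmogorov property.
\end{proof}

\begin{remark}\label{r.two}
The hypothesis $r>2$ provides the H\"older remainders in Lemmas~\ref{l.loop} and
\ref{l.step}. For a $C^2$ map these remainders need not be summable along an
orbit on which the weights $w_j$ are nearly constant. This happens when a center
exponent is close to $\chi^s+\chi^u$, and it is the reason why our argument does
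not cover $r=2$.
\end{remark}

\end{document}
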